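\documentclass[12pt]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prp}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}

\newcommand{\z}{\mathbb{Z}}
\newcommand{\q}{\mathbb{Q}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\KSp}{K\mathrm{Sp}}
\newcommand{\inc}{\mathrm{inc}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\fgt}{\mathrm{fgt}}
\newcommand{\hyp}{\mathrm{hyp}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\sd}{\mathrm{sd}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\et}{\eta_{\mathrm{top}}}
\newcommand{\arr}{\rightarrow}
\newcommand{\larr}{\longrightarrow}

\begin{document}

\title[Injectivity for the third homology]
{Injectivity for the third homology of general linear groups}
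\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $H_3(\GL_2(R),\z)\arr H_3(\GL_3(R),\z)$ is injective when $R$ is an infinite field, or a semilocal ring with infinite residue fields that contains a field of characteristic not $2$. Over every infinite field of characteristic $2$ we construct a finite dimensional local algebra for which it is not injective. We also identify the indecomposable $K_3$ of an infinite field with a subgroup of $H_3(\GL_2)$, and answer a question of Suslin in the negative.
\end{abstract}
\maketitle

\section*{Introduction}

Much of what is known about the low $K$-groups of a ring comes from the unstable homology of its general linear groups. Let $R$ be a commutative ring with many units, for instance a semilocal ring with infinite residue fields. By theorems of Suslin, Nesterenko--Suslin and Guin \cite{sus84, ns, guin}, the group $H_n(\GL_m(R),\z)$ is independent of $m\ge n$, and there is an exact sequence
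\[
H_n(\GL_{n-1}(R),\z)\larr H_n(\GL_n(R),\z)\larr K_n^M(R)\larr 0.
\]

Suslin conjectured that over an infinite field the kernel of the first map is torsion \cite[Problem 4.13]{sah}. Galatius, Kupers and Randal-Williams proved this, by showing that the map is injective with coefficients in any field in which $(n-1)!$ is invertible \cite{gkrw}; see also \cite{mir20}. With integral coefficients the first difficult case is
\[
\inc_\ast: H_3(\GL_2(R),\z)\larr H_3(\GL_3(R),\z).
\]
Improving on \cite{mir08}, Mirzaii described the kernel of this map for all rings with many units \cite{mir12}. He showed that it is killed by $2$, and that it vanishes if $R=\mathbb{R}$ or if every unit is a square. He expected it to vanish at least for fields; see also \cite[Section 5]{ht}.

In this article we prove that \emph{$\inc_\ast$ is injective for every infinite field} (Theorem \ref{fields}). We extend this to semilocal rings with infinite residue fields that contain a field of characteristic not $2$ (Theorem \ref{semilocal}). The restriction on the characteristic cannot be dropped: over every infinite field of characteristic $2$ there is a local algebra of dimension $27$ for which $\inc_\ast$ is \emph{not} injective (Theorem \ref{counter}). So the exponent $2$ in Mirzaii's theorem is optimal for rings with many units. We do not settle the case of local rings of mixed characteristic, nor that of non-semilocal algebras with many units in characteristic not $2$.

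The proof for fields passes through the symplectic group. By a theorem of Hutchinson and Tao \cite{ht}, the kernel of $\inc_\ast$ comes from $H_3(\SL_2)$. Using the complex of Schlichting and Sarwar \cite{ss} and a rigidity property of the punctured affine line, we show that a class in $H_3(\SL_2)$ that dies in $H_3(\Sp)$ already dies in $H_3(\GL_2)$. What remains is a stable problem, which we solve with Hermitian $K$-theory.

As an application we obtain, for every infinite field $F$,
\[
K_3(F)^\ind\simeq \mathrm{im}\big(H_3(\SL_2(F),\z)\arr H_3(\GL_2(F),\z)\big).
\]
Suslin asked whether $K_3(F)^\ind$ is the group of coinvariants $H_3(\SL_2(F),\z)_{F^\ast}$ \cite[Question 4.4]{sah}. This is true after inverting $2$ \cite{mir08}. Integrally it is equivalent to the injectivity of both $\inc_\ast$ and $H_3(\SL_2(F),\z)_{F^\ast}\arr H_3(\GL_2(F),\z)$ \cite{mir15}. We show that the answer is negative for $F=\q(t)$.

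\subsection*{Notation}
Rings are commutative, $F$ is an infinite field, and $H_i(G)$ means $H_i(G,\z)$. We omit the ring from $\GL_n$, $\SL_n$, $\Sp_{2n}$ when it is clear, and write $\GL$, $\SL$, $\Sp$ for the stable groups. For a unit $a$ we put
\[
a_1=\diag(a,1),\qquad a_2=\diag(1,a),\qquad a'=\diag(a,a^{-1}).
\]
We write $T\subset \GL_2(F)$ and $T'\subset \SL_2(F)$ for the diagonal subgroups, and $X_{hG}$ for the Borel construction of a $G$-space $X$.

\section{Some elements of the third homology of $\GL_2$}

For commuting elements $g_1,\dots,g_n$ of a group $G$, the class
\[
\cc(g_1,\dots,g_n)=\sum_{\sigma\in\Sigma_n}\mathrm{sign}(\sigma)[g_{\sigma(1)}|\cdots|g_{\sigma(n)}]\in H_n(G)
\]
is multilinear and alternating. Let $R$ be a ring with many units and let $V=R^\ast$. There is an injective homomorphism $\iota:K_2^M(R)\arr H_2(\GL_2)$ with $\iota\{b,c\}=\cc(b_1,c')$ (see \cite{guin} and \cite[Section 2]{mir12}). Multiplying by scalar matrices gives
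\[
\Phi:V\otimes K_2^M(R)\arr H_3(\GL_2),\qquad a\otimes\{b,c\}\mapsto \cc(aI,b_1,c').
\]
As in \cite{mir12}, we also consider the maps
\begin{align*}
\ell&:V^{\otimes 3}\arr H_3(\GL_2), & a\otimes b\otimes c&\mapsto \cc(a_1,b_2,c'),\\
\delta&:V^{\otimes 3}\arr V\otimes K_2^M(R), & a\otimes b\otimes c&\mapsto a\otimes\{b,c\}+b\otimes\{a,c\}.
\end{align*}

\begin{thm}[{\cite[Theorem 3.1, Remark 3.2]{mir12}}]\label{mirzaii}
The kernel of $\inc_\ast:H_3(\GL_2)\arr H_3(\GL_3)$ is $\ell(\ker\delta)$.
\end{thm}

\begin{lem}\label{symbols}
{\rm (i)} $\Phi(a\otimes\{b,c\})=\cc(a_1,b',c')=\cc(a_2,b',c')$. In particular $\cc(a',b',c')=0$ in $H_3(\GL_2)$, and $\Phi(a\otimes\{-1,b\})=0$.
\par{\rm (ii)} $\Phi\delta=-2\ell$, and $\Phi((-1)\otimes\kappa)=0$ for all $\kappa\in K_2^M(R)$.
\par{\rm (iii)} $\cc(b',c')=2\iota\{b,c\}$ in $H_2(\GL_2)$.
\par{\rm (iv)} The kernel of $V\otimes K_2^M(R)\arr K_3^M(R)$ is the image of $\delta$.
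\end{lem}
\begin{proof}
Conjugation by the permutation matrix exchanges $a_1$ with $a_2$ and inverts $a'$. This gives $\cc(b_2,c')=-\cc(b_1,c')$, hence (iii). It also gives $\cc(a_2,b_1,c')=-\cc(a_1,b_2,c')$, so that
\[
\Phi(a\otimes\{b,c\})=\cc(a_1,b_1,c')-\cc(a_1,b_2,c')=\cc(a_1,b',c')=\cc(a_2,b',c').
\]
Since $\{-1,b\}=\{b,b\}$, we obtain (i). In the second expression above, the first term is antisymmetric in $a,b$ and the second is symmetric. Thus $\Phi\delta=-2\ell$, and evaluating on $(-1)\otimes b\otimes c$ finishes (ii). The kernel in (iv) contains the image of $\delta$ and is generated by the elements $a\otimes\{1-a,c\}=-\delta(a\otimes c\otimes(1-a))$.
\end{proof}

We will use the following known results about an infinite field $F$. Here $\et$ is the topological Hopf map.

\begin{itemize}
\item[(K1)] For $n=2,3$, the elements of $K_n^M(F)$ killed by $2$ form the subgroup $\{-1\}K_{n-1}^M(F)$. For $n=2$ see \cite{sus87}, and for characteristic $2$ see \cite{izh}. In the remaining case the Milnor conjecture \cite{voe} gives $H^2(F,\z/2(3))=\tau\cdot K_2^M(F)/2$, and the Bockstein sends $\tau\kappa$ to $\{-1\}\kappa$.
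\item[(K2)] The Hurewicz map $h:K_3(F)\arr H_3(\SL)$ is onto, with kernel $\et K_2(F)=\{-1\}K_2(F)$ \cite[Corollary 5.2]{sus91}. So $K_3(F)^\ind=H_3(\SL)/h(K_3^M(F))$. The map $H_3(\SL)\arr H_3(\GL)=H_3(\GL_3)$ is injective. In $H_3(\GL)$, the class $h\{a,b,c\}$ is a linear combination of classes $\cc(g_1,g_2,g_3)$ of diagonal matrices, and its image in $K_3^M(F)$ is $\pm2\{a,b,c\}$ \cite[\S4]{sus84}.
\item[(K3)] The elements of $K_3(F)^\ind$ killed by $2$ form the image of $H_3(\{\pm I\})$, where $\{\pm I\}\subset\SL_2$. Indeed, there is one nonzero such element in characteristic not $2$ and none in characteristic $2$ \cite{lev, ms}. The image of $H_3(\{\pm I\})$ is already nonzero over $\overline{F}$ in characteristic not $2$, by the Bloch--Wigner sequence \cite{ds, sus91}.
\item[(K4)] The map $H_1(F^\ast,H_2(\SL_2))\arr H_1(F^\ast,H_2(\SL_3))$ is injective, and $H_3(\SL_2)\arr K_3(F)^\ind$ is surjective \cite[Theorem 3.2, Lemma 5.1]{ht}.
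\end{itemize}

The next lemma is a standard variant of a result of Suslin \cite{sus84, ns}.

\begin{lem}\label{unip}
Let $D$ be $T$ or $T'$, acting on an $F$-vector space $N$ by $\diag(a,d)\cdot v=ad^{-1}v$. Then $H_\ast(D)\simeq H_\ast(D\ltimes N)$.
\end{lem}
\begin{proof}
It suffices to show that $H_p(D,H_q(N,k))=0$ for $q>0$, where $k$ is the prime field of $F$. Choose $u_1,\dots,u_m\in F$, with $m>2q$, whose nonempty partial sums $u_J$ are all nonzero. Put $s=-\sum_{J\ne\emptyset}(-1)^{|J|}[(u_J)']\in\z[D]$. Its augmentation is $1$, so it acts as the identity on $H_p(D,-)$. It kills $N^{\otimes_k j}$ for $1\le j\le q$, because $u\mapsto (u^2)^{\otimes j}$ is a polynomial map of degree less than $m$ vanishing at $0$. Since $H_q(N,k)$ has a finite filtration by subquotients of these modules, $s$ is nilpotent on it.
\end{proof}

\section{The third homology of $\SL_2$ over a punctured line}

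Let $s_1,\dots,s_n\in F$ be distinct, and put $\pi_i=t-s_i$ and $A=F[t,\pi_1^{-1},\dots,\pi_n^{-1}]$. We study $H_3(\SL_2(A))$ through an action on a product of trees, as in \cite{knu, wendt}.

For $I\subseteq\{1,\dots,n\}$, let $\Gamma_I\subseteq\GL_2(F[t])$ consist of the matrices $g$ with $g_{21}(s_i)=0$ for all $i\in I$. The homomorphism
\[
\chi_I:\Gamma_I\arr F^\ast\times(F^\ast)^I,\qquad g\mapsto(\det g,(g_{11}(s_i))_{i\in I}),
\]
is surjective, since $\SL_2(F[t])\arr\SL_2(F)^I$ is surjective.

\begin{lem}\label{level}
The inclusions $\GL_2(F)\subset\Gamma_\emptyset$ and $T\subset\Gamma_{\{i\}}$ are homology isomorphisms. If $|I|\le2$, then $\chi_I$ induces an isomorphism on $H_1$.
\end{lem}
\begin{proof}
Let $B$ be the group of upper triangular matrices. Nagao's theorem says that $\GL_2(F[t])=\GL_2(F)\ast_{B(F)}B(F[t])$ \cite[II.1.6]{trees}. This group acts transitively on $\Omega=\mathbb{P}^1(F)^I$, with stabilizer $\Gamma_I$. So the classifying space of $\Gamma_I$ is the homotopy pushout of
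\[
\Omega_{h\GL_2(F)}\longleftarrow \Omega_{hB(F)}\larr \Omega_{hB(F[t])}.
\]
The orbits of $B(F[t])$ are represented by the points of $\{0,\infty\}^I$. By Lemma \ref{unip}, the stabilizers of these points in $B(F)$ and in $B(F[t])$ have the homology of $T$. If $|I|\le1$, then $B(F)$ has no other orbit, so the right hand map is a homology isomorphism. This proves the lemma for $|I|\le 1$.

If $|I|=2$, then $B(F)$ has one further orbit, that of $(0,1)$, whose stabilizer is the centre $Z$. It joins the two components of $\Omega_{h\GL_2(F)}$, each of which has the homology of $T$. Thus $H_1(\Gamma_I)$ is the quotient of $T\times T$ by the antidiagonal copy of $Z$. On the two factors, $\chi_I$ sends $\diag(a,d)$ to $(ad,a,a)$ and to $(ad,a,d)$. The kernel of the resulting map on $T\times T$ is exactly this copy of $Z$.
\end{proof}

\begin{prp}\label{rigid}
For $x\in F\setminus\{s_1,\dots,s_n\}$, let
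\[
e_x:H_3(\SL_2(A))\arr H_3(\GL_2(F))
\]
be induced by $t\mapsto x$. Then $e_x$ is independent of $x$.
\end{prp}
\begin{proof}
Let $\Gamma=\{g\in\GL_2(A):\det g\in F^\ast\}$. It acts, preserving types, on the product of the Bruhat--Tits trees of the valuations $\pi_1,\dots,\pi_n$. As $\SL_2(A)$ is dense in $\prod_i\SL_2(F((\pi_i)))$, the product $Q=[0,1]^n$ of the standard edges is a strict fundamental domain. For a vertex $\epsilon\in\{0,1\}^n$ put $d_\epsilon=\diag(1,\prod\pi_i^{\epsilon_i})$. The face $\sigma$ with set of directions $I$ and least vertex $\epsilon$ has stabilizer $\Gamma_\sigma=d_\epsilon\Gamma_Id_\epsilon^{-1}$. Consider the spectral sequence
\[
E^1_{p,q}=\bigoplus_{\dim\sigma=p}H_q(\Gamma_\sigma)\Rightarrow H_{p+q}(\Gamma).
\]
The row $q=0$ is the chain complex of $Q$, so $E^2_{3,0}=0$. The maps $\chi_I$ are compatible with passage to faces. They map the row $q=1$ onto the complex
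\[
F^\ast\otimes\Big(C_\ast(Q)\oplus\bigoplus_{i=1}^n C_\ast(Q,Q_i)\Big),
\]
where $Q_i$ is the union of the two facets on which the $i$-th coordinate is constant. This complex has homology only in degrees $0$ and $1$, and by Lemma \ref{level} the map is bijective in degrees $\le2$. So $E^2_{2,1}=0$.

Thus $H_3(\Gamma)$ comes from the $1$-skeleton. By Lemma \ref{level} it comes from $H_3(\mathcal Y)$, where $\mathcal Y$ is the classifying space of the graph of groups over the $1$-skeleton of $Q$ with vertex groups $d_\epsilon\GL_2(F)d_\epsilon^{-1}$ and edge groups $T$. Let $z\in H_3(\SL_2(A))$, and lift its image in $H_3(\Gamma)$ to $\tilde z\in H_3(\mathcal Y)$. Relative to the vertex spaces, $\tilde z$ has a component $u_e\in H_2(T)$ on each edge $e$. Let $u_i$ be the sum of the $u_e$ over the edges in direction $i$.

We claim that $u_i=\sum\cc(b',c')$ for some $b,c\in F^\ast$ such that $\sum\{b,c\}$ lies in $\{-1\}K_1^M(F)$. Projection to the $i$-th tree shows that $u_i$ is obtained from $z$ by the Mayer--Vietoris boundary map for that tree, followed by evaluation of the diagonal entries at $s_i$. As $z$ comes from $\SL_2(A)$, we get $u_i\in H_2(T')$, so $u_i=\sum\cc(b',c')$. At each vertex, the signed sum of the adjacent $u_e$ is zero in $H_2(\GL_2(F))$. Adding these relations over the vertices with $\epsilon_i=0$ shows that $u_i$ is zero in $H_2(\GL_2(F))$. The claim now follows from Lemma \ref{symbols}(iii) and (K1).

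Evaluation at $x$ gives a map $\mathcal Y\arr B\GL_2(F)$. Conjugating by $d_\epsilon(x)$, we deform it to a map which is the identity on each vertex space. On an edge in direction $i$, the new map is the self-homotopy of $BT\arr B\GL_2(F)$ given by $\diag(1,x-s_i)$. So for two points $x,y$, with $\lambda_i=(x-s_i)/(y-s_i)$, we have
\[
e_x(z)-e_y(z)=\pm\sum_i[\diag(1,\lambda_i)]\cdot u_i,
\]
where the product is taken in $H_\ast(T)$. By Lemma \ref{symbols}(i) and the claim, the $i$-th term is $\Phi(\lambda_i\otimes\sum\{b,c\})=0$.
\end{proof}

\section{The kernel of $H_3(\SL_2)\arr H_3(\Sp)$}

For a ring $A$, let $S_q(A)$ be the set of alternating $q\times q$ matrices whose principal Pfaffians of order $2$ and $4$ are units. The alternating sum of the maps that delete a row and the corresponding column makes $\z[S_\bullet(A)]$ a complex. The next lemma is a variant of a statement in \cite[Section 2]{ss}.

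\begin{lem}\label{skew}
The complex $\z[S_\bullet(F)]$ is acyclic.
\end{lem}
\begin{proof}
Call $M=(m_{ij})\in S_q(F)$ good if $m_{ij}-m_{ik}+m_{jk}\ne0$ for all $i<j<k$. Adjoining the first row $(0,1,\dots,1)$ to a good matrix gives an element of $S_{q+1}(F)$. So every cycle made of good matrices is a boundary.

We reduce to this case by barycentric subdivision. Given $M\in S_q(F)$, introduce an index $u_I$ for each nonempty $I\subseteq\{1,\dots,q\}$. By induction on $q$, we choose entries pairing $u_I$ with each $j\in I$ and with each $u_J$, $J\subsetneq I$. For proper $I$ we use the entries already chosen for the submatrix $M_I$. We require that each sequence
\[
(u_{I_1},\dots,u_{I_r},j_1,\dots,j_m),\qquad I_1\supsetneq\dots\supsetneq I_r\supseteq\{j_1<\dots<j_m\},
\]
define a matrix in $S_{r+m}(F)$, which is good if $m=0$. The new conditions say that finitely many nonconstant affine functions of the entries in the row of $u=u_{\{1,\dots,q\}}$ do not vanish, so they can be met. The usual formulas $\sd(M)=u\ast\sd(\partial M)$ and $P(M)=u\ast(M-P\partial M)$ now define operators on $\z[S_\bullet(F)]$ with $\partial P+P\partial=1-\sd$, and $\sd(M)$ is a combination of good matrices.
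\end{proof}

Let $A$ be an $F$-algebra which is a principal ideal domain. Let $X_p(A)$ be the set of tuples $(v_0,\dots,v_p)$ in the symplectic module $A^4$ such that $\langle v_i,v_j\rangle\in A^\ast$ for $i\ne j$, and any at most four of the vectors are part of a basis. This is the semi-simplicial set used in \cite{ss}. Put
\[
Y(A)=|X_\bullet(A)|_{h\Sp_4(A)},
\]
and let $Y^p(A)$ be the Borel construction of the $p$-skeleton. The group $\Sp_4(A)$ acts freely on $X_p(A)$ for $p\ge3$. For $p=3,4$, taking Gram matrices identifies the set of orbits with $S_{p+1}(A)$. This is because a unimodular alternating form over $A$ has a symplectic basis, and a vector is determined by its pairings with a basis. Hence
\begin{equation}\label{rel}
H_4(Y^4(A),Y^2(A))=\ker\big(\z[S_5(A)]\arr\z[S_4(A)]\big).
\end{equation}
The subgroup $\SL_2(A)$ fixing the first hyperbolic plane gives a map $B\SL_2(A)\arr Y^0(A)$.

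\begin{lem}\label{retract}
There is a retraction $r:H_3(Y^2(A))\arr H_3(\SL_2(A))$, natural in the $F$-algebra $A$.
\end{lem}
\begin{proof}
To a vertex $v$ attach the symplectic plane $P_v=v^\perp/Av$. For an edge $(u,v)$ we have isometries $P_u\leftarrow\{u,v\}^\perp\arr P_v$. This defines an equivariant local system of symplectic planes on the $1$-skeleton, and so a map $Y^1(A)\arr B\SL_2(A)$. Its restriction to $B\SL_2(A)$ is the identity.

For a triangle $(u,v,w)$, the vector
\[
\langle v,w\rangle u+\langle w,u\rangle v+\langle u,v\rangle w
\]
is orthogonal to $u$, $v$ and $w$. It defines an equivariant, flat, unimodular section of the local system on the boundary of the triangle. Therefore the composite
\[
\partial\Delta^2\times X_2(A)_{h\Sp_4(A)}\larr Y^1(A)\larr B\SL_2(A)
\]
lifts canonically to $BU$, where $U\simeq A$ is the upper unitriangular group. Let $W(A)$ be the homotopy pushout of
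\[
B\SL_2(A)\longleftarrow B(T'\ltimes U)\larr BT'.
\]
Since $U\arr T'$ is trivial, the lift extends our map to $Y^2(A)\arr W(A)$. By Lemma \ref{unip}, $B\SL_2(A)\arr W(A)$ is a homology isomorphism, and this gives $r$. Each step commutes with base change.
\end{proof}

\begin{thm}\label{symplectic}
If $x\in H_3(\SL_2(F))$ maps to zero in $H_3(\Sp(F))$, then it maps to zero in $H_3(\GL_2(F))$.
\end{thm}
\begin{proof}
By \cite[Theorem 1.1]{ss}, $H_3(\Sp_4(F))\simeq H_3(\Sp(F))$. Any finite set of tuples in $X_\bullet(F)$ can be coned off by a vector in general position, so $|X_\bullet(F)|$ is acyclic and $H_\ast(Y(F))=H_\ast(\Sp_4(F))$. Thus the image of $x$ in $H_3(Y^2(F))$ is the boundary of an element of $H_4(Y^4(F),Y^2(F))$.

By \eqref{rel}, each $M\in S_6(A)$ gives a class $\partial M\in H_4(Y^4(A),Y^2(A))$. Apply the connecting homomorphism and then $r$, and call the result $\gamma_A(M)\in H_3(\SL_2(A))$. By Lemmas \ref{skew} and \ref{retract}, $x$ is a linear combination of classes $\gamma_F(M)$. So it suffices to prove that the image $\gamma(M)$ of $\gamma_F(M)$ in $H_3(\GL_2(F))$ is zero for all $M\in S_6(F)$.

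Suppose that $M,M'\in S_6(F)$ differ in only one entry above the diagonal. Replace this entry by $t$. The principal Pfaffians of order $2$ and $4$ become nonzero polynomials of degree at most one. Inverting them gives a ring $A$ as in Section 2, and a matrix $M(t)\in S_6(A)$ which specializes to $M$ and to $M'$. By naturality and Proposition \ref{rigid}, $\gamma(M)=\gamma(M')$.

Any two elements of $S_6(F)$ can be changed into the same sufficiently general matrix, one entry at a time, without leaving $S_6(F)$. Hence $\gamma$ is constant. If $M$ is the Gram matrix of an element of $X_5(F)$, then $\partial M$ vanishes in $H_4(Y(F),Y^2(F))$, so $\gamma(M)=0$. Therefore $\gamma=0$.
\end{proof}

\section{The kernel of $H_3(\Sp)\arr H_3(\SL)$}

Let $\GW^n_i$ be the $i$-th symmetric Grothendieck--Witt group of perfect complexes with the $n$-th shifted duality. We need the following facts.

\begin{itemize}
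\item[(G1)] There are natural exact sequences, induced by maps of spectra,
\[
\GW^n_i\xrightarrow{\fgt}K_i\xrightarrow{\hyp}\GW^{n+1}_i\xrightarrow{\ \eta\ }\GW^n_{i-1}\xrightarrow{\fgt}K_{i-1}.
\]
See \cite[Theorem 6.1]{sch} when $2$ is invertible, and \cite{cdh2} in general.
\item[(G2)] For a field $k$ and $i\ge1$ we have $\GW^2_i(k)=\KSp_i(k):=\pi_iB\Sp(k)^+$. Up to sign, $\fgt$ and $\hyp$ are then induced by the inclusion $\Sp\subset\GL$ and the hyperbolic embedding $\GL\arr\Sp$. In characteristic $2$ this is the comparison of \cite{hs} together with \cite[\S1.3]{cdh3}. In that characteristic symmetric and skew-symmetric structures coincide, so $\GW^n_i(k)\simeq\GW^{n+2}_i(k)$, compatibly with $\fgt$ up to sign.
\item[(G3)] For rings containing $1/2$, the groups $\GW^\ast_\ast$ commute with filtered colimits and form a ring, and (G1) is a sequence of modules over this ring \cite{sch}. For a field $k$ of characteristic not $2$, the group $\GW^{-1}_0(k)\simeq\z/2$ is generated by $\hyp(1)$. Moreover $\GW^0_1(k)=\mathrm{O}(k)^{\mathrm{ab}}$ is detected by the determinant and the spinor norm. Thus $\hyp$ identifies $k^\ast/k^{\ast2}$ with the kernel of $\fgt:\GW^0_1(k)\arr k^\ast$.
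\item[(G4)] For $q$ odd, $\fgt:\KSp_3(\mathbb{F}_q)\arr K_3(\mathbb{F}_q)$ is an isomorphism \cite{fri}.
\end{itemize}

In characteristic not $2$, the next result is closely related to Bachmann's computation of the slices of Hermitian $K$-theory \cite{bac}. We give a direct argument.

\begin{prp}\label{stable}
The kernel of $H_3(\Sp(F))\arr H_3(\SL(F))$ is contained in the image of the map $\hyp_\ast:H_3(\SL(F))\arr H_3(\Sp(F))$.
\end{prp}
\begin{proof}
Since $B\Sp^+$ is simply connected, the Hurewicz map $\KSp_3\arr H_3(\Sp)$ is onto, and it kills $\et\KSp_2$. The map $\fgt:\KSp_2\arr K_2$ is onto, since Steinberg symbols come from $\SL_2=\Sp_2$. So by (K2), any element of our kernel is the Hurewicz image of some $y\in\GW^2_3$ with $\fgt(y)=0$. It suffices to show that $y\in\hyp(K_3)+\et\KSp_2$.

Suppose that $F$ has characteristic $2$. By (G2), $\GW^0_1=\KSp_1=0$ and $\fgt:\GW^0_2\arr K_2$ is onto. Then (G1) gives $\GW^1_2=0$, and so $\hyp:K_3\arr\GW^2_3$ is onto.

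Now suppose that the characteristic is not $2$. We first show that $\eta^2y=0$. By (G1) and (G3) we have $y=\eta z$ and $\eta^3z=\hyp(a)$, with $z\in\GW^3_4(F)$ and $a\in F^\ast$. The elements $z$, $a$ and the second identity are defined over a finitely generated subring $A\subseteq F$ containing $1/2$. The residue field $k$ of any maximal ideal of $A$ is finite, so by (G4) the map $\eta:\GW^3_4(k)\arr\GW^2_3(k)$ is zero. By (G3), $a$ is a square in $k$. The Chebotarev theorem for finitely generated domains \cite{serre} now shows that $a$ is a square in the fraction field of $A$. Hence $\eta^2y=\hyp(a)=0$.

It follows that $\eta y=\hyp(\fgt(\kappa))$ for some $\kappa\in\GW^2_2$. The class $\epsilon=\et\cdot1\in\GW^0_1$ has determinant $-1$, so it is not hyperbolic. Thus $\eta\epsilon\ne0$, which means that $\eta\epsilon=\hyp(1)$. Therefore
\[
\eta y=\kappa\cdot\hyp(1)=\eta(\epsilon\kappa)=\eta(\et\kappa).
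\]
Signs play no role here, because $2\epsilon=0$. By (G1), $y-\et\kappa\in\hyp(K_3)$.
\end{proof}

\section{The kernel of $H_3(\GL_2)\arr H_3(\GL_3)$}

\begin{thm}\label{fields}
For every infinite field $F$, the sequence
\[
0\larr H_3(\GL_2(F))\overset{\inc_\ast}{\larr} H_3(\GL_3(F))\larr K_3^M(F)\larr0
\]
is exact.
\end{thm}
\begin{proof}
Only the injectivity of $\inc_\ast$ is new. Let $x\in\ker(\inc_\ast)$. For $n=2,3$, consider the spectral sequence of the split extension $\SL_n\arr\GL_n\arr F^\ast$. Since $H_1(\SL_n)=0$, it filters $H_3(\GL_n)$ with three quotients: the image of $H_3(\SL_n)$, the group $H_1(F^\ast,H_2(\SL_n))$, and $H_3(F^\ast)$. By (K4), $x$ is the image of some $\tilde x\in H_3(\SL_2)$. By (K2), $\tilde x$ dies in $H_3(\SL)$. So by Proposition \ref{stable}, the image of $\tilde x$ in $H_3(\Sp)$ is $\hyp_\ast(\xi)$ for some $\xi\in H_3(\SL)$.

Let $N\subseteq H_3(\Sp)$ be the image of the kernel of $H_3(\SL_2)\arr H_3(\GL_2)$. By Theorem \ref{symplectic}, it is enough to prove that $\hyp_\ast(\xi)\in N$. Note that $N$ dies in $H_3(\SL)$.

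First we show that $\hyp_\ast h(K_3^M(F))\subseteq N$. By (K2), an element of this group is a combination of classes $\cc(g_1,g_2,g_3)$, where each $g_i$ is a diagonal matrix in a single factor of some $(\SL_2)^m\subset\Sp_{2m}$. As $H_1(\SL_2)=0$, such a class vanishes unless all three matrices lie in the same factor. In that case it is the image of a class $\cc(a',b',c')$, and so lies in $N$ by Lemma \ref{symbols}(i).

By (K4), $\xi=\xi_0+h(\mu)$, where $\mu\in K_3^M(F)$ and $\xi_0$ is the image of a class $\tilde\xi_0\in H_3(\SL_2)$. The hyperbolic embedding $\SL_2\arr\Sp_4\subset\SL_4$ is conjugate in $\SL_4$ to $g\mapsto\diag(g,g)$, and $H_3(\SL_2\times\SL_2)=H_3(\SL_2)^{\oplus2}$. So the image of $\hyp_\ast(\xi)$ in $H_3(\SL)$, which is zero, equals $2\xi_0$. By (K3), after changing $\mu$ we may assume that $\tilde\xi_0$ comes from $H_3(\{\pm I\})$. The hyperbolic image of $-I$ is $(-I,-I)\in\SL_2\times\SL_2\subset\Sp_4$. Hence $\hyp_\ast(\xi_0)$ is the image of $2\tilde\xi_0=0$, and $\hyp_\ast(\xi)=\hyp_\ast h(\mu)\in N$.
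\end{proof}

To pass to semilocal rings we move the Steinberg relations into general position. For any ring $R$, with $V=R^\ast$, the map $\ell$ is defined, and so are
\[
\varphi(a\otimes b\otimes c)=\cc(a_1,b',c'),\qquad \sigma(a\otimes b\otimes c)=a\otimes b\otimes c+b\otimes a\otimes c.
\]
A \emph{datum} over $R$ is a family $(y;w_j,x_j)_{1\le j\le m}$, with $y\in V^{\otimes3}$ and $w_j,x_j,1-x_j\in V$, such that
\[
\sigma y-\sum_jw_j\otimes x_j\otimes(1-x_j)=2\rho
\]
for some $\rho\in V^{\otimes3}$. We put $\Theta=\ell(y)+\varphi(\rho)\in H_3(\GL_2(R))$.

\begin{lem}\label{move}
Let $R$ be a connected ring with many units, with $1/2\in R$.
\par{\rm (i)} $\Theta$ does not depend on $\rho$. It does not change if $y$ is altered by an element of $2V^{\otimes3}$, or $w_j$ by a square.
\par{\rm (ii)} $\Theta$ does not change if $x_j$ is replaced by $x_j\alpha^2$, where $\alpha$, $\beta$ and $\alpha^2-\beta^2$ are units and $x_j\alpha^2+(1-x_j)\beta^2=1$.
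\par{\rm (iii)} If $R$ is a field, then $\Theta=0$.
\end{lem}
\begin{proof}
(i) The only square roots of $1$ in $R$ are $\pm1$. Decomposing finitely generated subgroups of $V$ into cyclic groups, we see that the elements of $V^{\otimes3}$ killed by $2$ are sums of pure tensors with an entry $-1$. By Lemma \ref{symbols}, $\varphi$ kills these. The same lemma gives $\varphi\sigma=-2\ell$ and $\varphi(v\otimes x\otimes(1-x))=0$, which prove the other two assertions.

(ii) Write $x=x_j$. The class $\Theta$ changes by $-\Phi(w_j\otimes\kappa)$, where
\[
\kappa=\{\alpha,1-x\}+\{x,\beta\}+2\{\alpha,\beta\}.
\]
We compute modulo $\{-1\}K_1^M(R)$, where $\{u,1-u^2\}\equiv0$ whenever this symbol is defined. Put $D=\alpha^2-\beta^2$ and $\omega=\alpha/\beta$. Then $xD=1-\beta^2$, $(1-x)D=\alpha^2-1$ and $D=\beta^2(\omega^2-1)$. Hence
\[
\kappa\equiv-\{\omega,D\}+2\{\alpha,\beta\}\equiv-2\{\omega,\beta\}+2\{\alpha,\beta\}\equiv0,
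\]
and Lemma \ref{symbols}(i) applies.

(iii) Let $\bar\rho$ be the image of $\rho$ in $V\otimes K_2^M(R)$. Then $\delta y=2\bar\rho$, so the image of $\bar\rho$ in $K_3^M(R)$ is killed by $2$. By (K1) and Lemma \ref{symbols}(iv), $\bar\rho=(-1)\otimes\kappa+\delta\tilde y$ for some $\kappa$ and $\tilde y$. Then $\delta(y-2\tilde y)=0$, so $\ell(y)=2\ell(\tilde y)$ by Theorems \ref{mirzaii} and \ref{fields}. On the other hand $\varphi(\rho)=\Phi(\bar\rho)=-2\ell(\tilde y)$ by Lemma \ref{symbols}(ii).
\end{proof}

\begin{thm}\label{semilocal}
Let $R$ be a semilocal ring with infinite residue fields that contains a field $k$ of characteristic not $2$. Then $\inc_\ast:H_3(\GL_2(R))\arr H_3(\GL_3(R))$ is injective.
\end{thm}
\begin{proof}
The map $H_i(\GL_2)\arr H_i(\GL_3)$ is bijective for $i\le2$, so the K\"unneth formula reduces us to connected $R$. By Theorem \ref{mirzaii} we must show that $\ell(y)=0$ whenever $\delta y=0$. Such a $y$ is part of a datum $(y;w_j,x_j)$ with $\rho=0$ and $m\ge1$, and for this datum $\Theta=\ell(y)$.

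Choose $v_1,\dots,v_n\in V$, linearly independent modulo squares, so that
\[
y\equiv Y(v),\quad w_j\equiv v^{g_j},\quad x_j=v^{e_j}\xi_j^2,\quad 1-x_j=v^{f_j}\zeta_j^2.
\]
Here $Y\in(\z^n)^{\otimes3}$, $g_j,e_j,f_j\in\z^n$ and $\xi_j,\zeta_j\in V$, and the congruences are modulo $2V^{\otimes3}$ and modulo squares. Independence gives $\sigma Y\equiv\sum g_j\otimes e_j\otimes f_j\pmod 2$.

Let $C$ be the affine $k$-variety with invertible coordinates $v_i,\xi_j,\zeta_j$ and equations $v^{e_j}\xi_j^2+v^{f_j}\zeta_j^2=1$. It is smooth over $\mathbb{G}_m^n$, and its fibres are products of dense open subsets of smooth conics. So $C$ is geometrically integral. The family $(Y(v);v^{g_j},v^{e_j}\xi_j^2)$ is a datum over $k[C]$. Choosing $\rho$ for it gives a class $\Theta_C\in H_3(\GL_2(k[C]))$. By Lemma \ref{move}(iii), $\Theta_C$ vanishes over $k(C)$, and hence over $k[C][1/f]$ for some $f\ne0$.

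Let $s\in V^n$, and let $\alpha_j,\beta_j\in V$ satisfy $x_j\alpha_j^2+(1-x_j)\beta_j^2=1$ and $\alpha_j^2-\beta_j^2\in V$. Then
\[
p=(v_is_i^2,\ \xi_j\alpha_js^{-e_j},\ \zeta_j\beta_js^{-f_j})
\]
is a point of $C(R)$. By Lemma \ref{move}(i) and (ii), $\Theta_C$ specializes at $p$ to $\ell(y)$. Parametrize the $j$-th conic by the slopes of the lines through its point $(1,1)$. Over each residue field of $R$, the point $p$ is then given by a dominant rational map from an affine space to $C$. There are finitely many residue fields, and they are infinite. So by the Chinese remainder theorem we can choose the parameters in $R$ so that $p$ is defined and $f(p)$ is a unit. Hence $\ell(y)=0$.
\end{proof}

\begin{thm}\label{counter}
Let $k$ be an infinite field of characteristic $2$. Let $R$ be the quotient of $k[p_1,\dots,p_4,q_1,\dots,q_4]$ by all monomials of degree $3$ and by the elements
\[
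p_i^2,\qquad q_i^2,\qquad p_iq_i,\qquad p_ip_j-q_iq_j\quad(i\ne j).
\]
Then $\inc_\ast:H_3(\GL_2(R))\arr H_3(\GL_3(R))$ is not injective.
\end{thm}
\begin{proof}
We have $R=k\oplus N\oplus N'$, where $N=\bigoplus_iN_i$ with $N_i=kp_i\oplus kq_i$, and $N'=\bigoplus_{i<j}N_iN_j$ with $\dim N_iN_j=3$. Throughout the proof, $\{i,j,m,n\}=\{1,2,3,4\}$. Put $r_{ij}=p_mp_n=q_mq_n$ and
\[
y=\sum_{i\ne j}(1+p_i)\otimes(1+q_j)\otimes(1+r_{ij}).
\]
We show that $\delta y=0$ and $\ell(y)\ne0$. By Theorem \ref{mirzaii} this is enough.

We use Dennis--Stein symbols in $K_2^M(R)=K_2(R)$ \cite[III.5.11]{weibel}. If $a,b$ lie in the maximal ideal and $ab=0$, then $\{1+a,1+b\}=\langle1+a,b\rangle=\langle a,b\rangle$. The relation $\langle a,bc\rangle+\langle b,ca\rangle+\langle c,ab\rangle=0$ therefore gives
\[
\sum_{j:\,j\ne i}\{1+q_j,1+r_{ij}\}=0,\qquad \sum_{i:\,i\ne j}\{1+p_i,1+r_{ij}\}=0.
\]
Hence $\delta y=0$.

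To detect $\ell(y)$ we construct a $3$-cocycle with values in $k$. Let $\lambda$ be the multilinear form on $N_1\times\dots\times N_4$ which is $1$ on $(p_1,q_2,q_3,q_4)$ and $0$ on all other tuples of basis vectors. The map
\[
N_j\otimes N_m\otimes N_n\larr (N_j\otimes N_mN_n)\oplus(N_m\otimes N_jN_n)\oplus(N_n\otimes N_jN_m)
\]
is injective. Indeed, the kernel of its first component consists of the tensors $u\otimes(p_m\otimes p_n+q_m\otimes q_n)$, and the third component kills such a tensor only if $u=0$. So there is a trilinear form $\theta$ on $N\times N\times N'$, supported on the summands $N_i\times N_j\times N_mN_n$, such that for each $i$ and all $x_a\in N_a$,
\begin{equation}\label{theta}
\sum_{j:\,j\ne i}\theta(x_i,x_j,x_mx_n)=\lambda(x_1,x_2,x_3,x_4).
\end{equation}
Define a trilinear form $\psi$ on $M_2(N)\times M_2(N)\times M_2(N')$ by
\[
\psi(Ax,Bu,Cr)=\tr(A)\,\tr(BC)\,\theta(x,u,r),\qquad A,B,C\in M_2(k).
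\]

Write $\GL_2(R)=G\rtimes\GL_2(k)$. The elements of $G$ are the matrices $g=1+X+X'$ with $X\in M_2(N)$ and $X'\in M_2(N')$. Below, ``invariant'' means invariant under conjugation by $\GL_2(k)$. The invariant cochain $f_1(g_1,g_2,g_3)=\psi(X_1,X_2,X_3')$ on $G$ has coboundary
\[
E(X_1,X_2,X_3,X_4)=\psi(X_1,X_2,X_3X_4).
\]
For any invariant $4$-linear form $L$ on $M_2(N)$, consider the invariant cochains
\begin{equation}\label{correct}
L(X_1,X_1,X_2,X_3),\quad L(X_1,X_2,X_2,X_3),\quad L(X_1,X_2,X_3,X_3).
\end{equation}
Their coboundaries are the forms $L+L\tau$, where $\tau$ runs over the three adjacent transpositions. Split $E$ into its $24$ components with respect to $N=\bigoplus N_a$, and reorder the arguments of each. We find that, modulo these coboundaries, $E$ is congruent to
\[
\bar E=\sum_{\pi\in\Sigma_4}E(Y_{\pi(1)},Y_{\pi(2)},Y_{\pi(3)},Y_{\pi(4)}),
\]
where $Y_a$ is the component of $X_a$ in $M_2(N_a)$. Put $\Omega(A,B,C)=\tr(ABC+ACB)$. For $Y_a=A_ax_a$, equation \eqref{theta} gives
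\[
\bar E=\lambda(x_1,x_2,x_3,x_4)\sum_{i=1}^4\tr(A_i)\,\Omega(A_j,A_m,A_n).
\]
The last sum is the alternating form $\tr\wedge\Omega$. In characteristic $2$, both $\tr$ and $\Omega$ descend to the three dimensional space $M_2(k)/kI$. So $\tr\wedge\Omega=0$ and $\bar E=0$.

Thus there is a sum $f_0$ of cochains \eqref{correct} such that $f=f_0+f_1$ is an invariant cocycle on $G$. It extends to the semidirect product by the formula
\[
(g_1\gamma_1,g_2\gamma_2,g_3\gamma_3)\mapsto f(g_1,{}^{\gamma_1}g_2,{}^{\gamma_1\gamma_2}g_3),\qquad \gamma_a\in\GL_2(k).
\]
The $(i,j)$ term of $\ell(y)$ is $\cc(1+p_iE_{11},1+q_jE_{22},1+r_{ij}I)$, where $E_{11}$ and $E_{22}$ are matrix units. The cochain $f_0$ vanishes on this cycle, because the last matrix has $X=0$. The value of $f_1$ on it is $\theta(p_i,q_j,r_{ij})+\theta(q_j,p_i,r_{ij})$. By \eqref{theta}, $f(\ell(y))$ is therefore the sum of the values of $\lambda$ on the eight tuples of basis vectors with exactly one $p$ or exactly one $q$. This sum is $1$.
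\end{proof}

\section{The indecomposable part of $K_3$}

\begin{cor}\label{ind}
For every infinite field $F$, the image of $H_3(\SL_2(F))$ in $H_3(\GL_2(F))$ is naturally isomorphic to $K_3(F)^\ind$.
\end{cor}
\begin{proof}
By Theorem \ref{fields} and (K2), this image is isomorphic to the image $D$ of $H_3(\SL_2)$ in $H_3(\SL)$. By (K4), $D$ surjects onto $K_3(F)^\ind$. Suppose that $h(\mu)\in D$ with $\mu\in K_3^M(F)$. Since $h(\mu)$ comes from $H_3(\GL_2)$, (K2) gives $2\mu=0$. Then $h(\mu)=0$ by (K1) and (K2).
\end{proof}

The image in Corollary \ref{ind} cannot be replaced by the coinvariants. The residue map used to show this is a variant of Hutchinson's specialization homomorphisms \cite{hut}.

\begin{prp}
For $F=\q(t)$, the map $H_3(\SL_2(F))_{F^\ast}\arr K_3(F)^\ind$ has infinite kernel.
\end{prp}
\begin{proof}
The target is $K_3(\q)^\ind\simeq\z/24$, so it suffices to show that the source is infinite. Let $\mathcal O=\q[t]_{(t)}$ and $\Pi=\left(\begin{smallmatrix}0&1\\t&0\end{smallmatrix}\right)$. Then $\SL_2(F)$ is the amalgam of $\SL_2(\mathcal O)$ and $\Pi\,\SL_2(\mathcal O)\Pi^{-1}$ along their intersection $\Gamma$ \cite[II.1.4]{trees}. The Mayer--Vietoris boundary and the character $g\mapsto g_{11}(0)$ of $\Gamma$ give a map
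\[
\partial:H_3(\SL_2(F))\larr H_2(\Gamma)\larr H_2(\q^\ast)=\textstyle\bigwedge^2\q^\ast.
\]
Conjugation by $\diag(u,1)$, for $u\in\mathcal O^\ast$, does not change $\partial$. Conjugation by $\Pi$ exchanges the two factors and inverts the character, so it changes the sign of $\partial$. Let $J$ be the image of $\partial$ modulo torsion. Then $H_3(\SL_2(F))_{F^\ast}$ surjects onto $J/2J$.

By Mayer--Vietoris, the image of $\partial$ contains the kernel of the map $\bigwedge^2\q^\ast\arr H_2(\SL_2(\q))$ induced by the diagonal torus. The group $H_2(\SL_2(\q))\simeq K_2^{MW}(\q)$ has rank one \cite{sus87}, while $\bigwedge^2\q^\ast$ modulo torsion is free of infinite rank. So $J$ is free of infinite rank, and $J/2J$ is infinite.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bac} T. Bachmann, \emph{The generalized slices of Hermitian $K$-theory}, J. Topol. 10 (2017).

\bibitem{cdh2} B. Calm\`es, E. Dotto, Y. Harpaz, F. Hebestreit, M. Land, K. Moi, D. Nardin, T. Nikolaus, W. Steimle, \emph{Hermitian $K$-theory for stable $\infty$-categories II: Cobordism categories and additivity}, arXiv:2009.07224.

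\bibitem{cdh3} B. Calm\`es et al., \emph{Hermitian $K$-theory for stable $\infty$-categories III: Grothendieck--Witt groups of rings}, arXiv:2009.07225.

\bibitem{ds} J. L. Dupont, C.-H. Sah, \emph{Scissors congruences II}, J. Pure Appl. Algebra 25 (1982).

\bibitem{fri} E. M. Friedlander, \emph{Computations of $K$-theories of finite fields}, Topology 15 (1976).

\bibitem{gkrw} S. Galatius, A. Kupers, O. Randal-Williams, \emph{$E_\infty$-cells and general linear groups of infinite fields}, arXiv:2005.05620.

\bibitem{guin} D. Guin, \emph{Homologie du groupe lin\'eaire et $K$-th\'eorie de Milnor des anneaux}, J. Algebra 123 (1989).

\bibitem{hs} F. Hebestreit, W. Steimle, \emph{Stable moduli spaces of hermitian forms}, arXiv:2103.13911.

\bibitem{hut} K. Hutchinson, \emph{A refined Bloch group and the third homology of $\SL_2$ of a field}, arXiv:1101.3279.

\bibitem{ht} K. Hutchinson, L. Tao, \emph{The third homology of the special linear group of a field}, J. Pure Appl. Algebra 213 (2009); arXiv:0808.0625.

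\bibitem{izh} O. Izhboldin, \emph{On $p$-torsion in $K^M_\ast$ for fields of characteristic $p$}, Adv. Soviet Math. 4 (1991).

\bibitem{knu} K. P. Knudson, \emph{Homology of linear groups}, Progr. Math. 193, Birkh\"auser, 2001.

\bibitem{lev} M. Levine, \emph{The indecomposable $K_3$ of fields}, Ann. Sci. \'Ecole Norm. Sup. 22 (1989).

\bibitem{ms} A. S. Merkurjev, A. A. Suslin, \emph{The group $K_3$ for a field}, Math. USSR-Izv. 36 (1991).

\bibitem{mir08} B. Mirzaii, \emph{Third homology of general linear groups}, J. Algebra 320 (2008).

\bibitem{mir12} B. Mirzaii, \emph{Third homology of general linear groups over rings with many units}, J. Algebra 350 (2012).

\bibitem{mir15} B. Mirzaii, \emph{Third homology of $\SL_2$ and the indecomposable $K_3$}, arXiv:1108.5900.

\bibitem{mir20} B. Mirzaii, \emph{Homology of $\GL_n$ over infinite fields outside the stability range}, arXiv:2011.03820.

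\bibitem{ns} Yu. P. Nesterenko, A. A. Suslin, \emph{Homology of the general linear group over a local ring, and Milnor's $K$-theory}, Math. USSR-Izv. 34 (1990).

\bibitem{sah} C.-H. Sah, \emph{Homology of classical Lie groups made discrete III}, J. Pure Appl. Algebra 56 (1989).

\bibitem{sch} M. Schlichting, \emph{Hermitian $K$-theory, derived equivalences and Karoubi's fundamental theorem}, J. Pure Appl. Algebra 221 (2017).

\bibitem{ss} M. Schlichting, H. P. Sarwar, \emph{The third homology of symplectic groups and algebraic $K$-theory}, arXiv:2111.01539.

\bibitem{serre} J.-P. Serre, \emph{Zeta and $L$ functions}, in: Arithmetical Algebraic Geometry, Harper \& Row, 1965.

\bibitem{trees} J.-P. Serre, \emph{Trees}, Springer, 1980.

\bibitem{sus84} A. A. Suslin, \emph{Homology of $\GL_n$, characteristic classes and Milnor $K$-theory}, Lecture Notes in Math. 1046, Springer, 1984.

\bibitem{sus87} A. A. Suslin, \emph{Torsion in $K_2$ of fields}, $K$-Theory 1 (1987).

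\bibitem{sus91} A. A. Suslin, \emph{$K_3$ of a field and the Bloch group}, Proc. Steklov Inst. Math. 183 (1991).

\bibitem{voe} V. Voevodsky, \emph{Motivic cohomology with $\z/2$-coefficients}, Publ. Math. IH\'ES 98 (2003).

\bibitem{weibel} C. A. Weibel, \emph{The $K$-book}, Grad. Stud. Math. 145, Amer. Math. Soc., 2013.

\bibitem{wendt} M. Wendt, \emph{Homology of $\SL_2$ over function fields I: parabolic subcomplexes}, J. Reine Angew. Math. 739 (2018).

\end{thebibliography}

\end{document}
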